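# An Ichino–Ikeda formula for Fourier–Jacobi periods on $G_2\times\widetilde{\mathrm{SL}}_2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We express the square of the Fourier–Jacobi period of cusp forms on $G_2$ and $\widetilde{\mathrm{SL}}_2$ through the central value of an $L$-function of degree 14. The formula is exact when the representation of $\widetilde{\mathrm{SL}}_2$ is a principal series at every place. In general it holds up to a factor which depends on that representation only through finitely many local components.

## 1. Introduction

Let $F$ be a number field, $\mathbb A$ its ring of adeles and $\psi$ a nontrivial character of $F\backslash\mathbb A$. We write $[H]=H(F)\backslash H(\mathbb A)$. In [Zh], Zhang computed the Fourier–Jacobi periods of certain Eisenstein series on the split group $G_2$, and asked whether the Gan–Gross–Prasad conjecture extends to these periods. This paper treats the refined form of that question, for cusp forms.

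Let $\alpha$ and $\beta$ be the short and long simple roots of $G_2$. Let $J=\mathrm{SL}_2\ltimes V$ be the derived group of the maximal parabolic subgroup whose Levi contains $U_\beta$. Let $\tilde\pi$ be an irreducible genuine cuspidal representation of $\widetilde{\mathrm{SL}}_2(\mathbb A)$ orthogonal to the elementary theta series. Its Shimura–Waldspurger lift $\tau=Wd_\psi(\tilde\pi)$ is a cuspidal representation of $\mathrm{PGL}_2(\mathbb A)$. Products of forms in $\tilde\pi$ with conjugates of theta series give a representation $\rho=\tilde\pi\otimes\overline{\omega_\psi}$ on functions on $[J]$. For a cusp form $\varphi$ on $G_2(\mathbb A)$ and $\xi\in\rho$, the period is
$$\mathcal P(\varphi,\xi)=\int_{[J]}\varphi(j)\xi(j)\,dj .$$
This is the period of [Zh] for the character $\psi^{-1}$.

Let $\pi$ be an irreducible cuspidal representation of $G_2(\mathbb A)$. We assume that it has a weak lift $\Pi$ to $\mathrm{GL}_7$ which is an isobaric sum of distinct cuspidal representations of orthogonal type. This holds for every globally generic $\pi$ that does not come from $\mathrm{PGL}_3$; see [GRS2] and [Ge, Theorem 1.4]. We do not assume that $\pi$ is generic or tempered.

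Throughout, $S$ is a finite set of places, sufficiently large in terms of $\pi$ and $\psi$ alone. **We assume that $\tilde\pi$ is unramified outside $S$ and tempered at the places in $S$.** All vectors are spherical outside $S$. Put
$$\mathcal L(\pi,\tau)=\frac{L^S(1/2,\Pi\times\tau)}{L^S(1,\tau,\mathrm{Sym}^2)} .$$
When $\tilde\pi$ is a principal series at each place in $S$, let $Z_S(\varphi,\xi)$ be Ginzburg's local zeta integral [Gi] of the Whittaker function of $\varphi$. It is recalled in (2.1).

**Theorem 1.1.** *Suppose that $\tilde\pi_v$ is a principal series for all $v\in S$. Then for all $\varphi\in\pi$ and $\xi\in\rho$,*
$$|\mathcal P(\varphi,\xi)|^2=\tfrac12\,\mathcal L(\pi,\tau)\,|Z_S(\varphi,\xi)|^2 .$$

Together with Ge's formula for Whittaker coefficients, this gives a formula of the shape conjectured for classical groups by Ichino–Ikeda [II] and Xue [Xu]. Following [Ge], a generic $\pi$ is *strongly generic* if it is orthogonal to the cusp forms with vanishing Whittaker function, and $\mathcal S_\pi$ denotes its component group.

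**Corollary 1.2.** *Suppose in addition that $\pi$ is strongly generic and tempered at the archimedean places. Then*
$$|\mathcal P(\varphi,\xi)|^2=\frac{\zeta^S(2)\zeta^S(6)}{2|\mathcal S_\pi|}\cdot\frac{L^S(1/2,\Pi\times\tau)}{L^S(1,\pi,\mathrm{Ad})\,L^S(1,\tau,\mathrm{Ad})}\cdot\alpha_S(\varphi,\xi),$$
*where $\alpha_S$ is the local period of §7.3, normalized by the Petersson inner products.*

For arbitrary local components, including discrete series and supercuspidal ones, we prove the analogue of Waldspurger's proportionality theorem [Wa].

**Theorem 1.3.** *If $\mathcal P$ is nonzero on $\pi\times\rho$, then $\mathcal L(\pi,\tau)\ne0$. Suppose that $\tilde\pi_1,\tilde\pi_2$ have isomorphic components at all $v\in S$, and that $\xi_1\in\rho_1$, $\xi_2\in\rho_2$ correspond under a $J(F_S)$-equivariant isometry. Then for all $\varphi\in\pi$,*
$$|\mathcal P(\varphi,\xi_1)|^2\,\mathcal L(\pi,\tau_2)=|\mathcal P(\varphi,\xi_2)|^2\,\mathcal L(\pi,\tau_1).$$

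We do not evaluate the constant of proportionality when some $\tilde\pi_v$ is square-integrable; see Remark 7.3.

The closest earlier results are the integrals of Ginzburg [Gi] and Zhang [Zh]. In each, one of the two forms is an Eisenstein series, so the period unfolds. With two cusp forms it does not. The representation $\mathbb C^7\otimes\mathbb C^2$ is the one predicted by relative Langlands duality; see [FU]. For Fourier–Jacobi periods on unitary groups the refined formula is a theorem of Boisseau–Lu–Xue [BLX], proved with relative trace formulas.

We move the period to $\mathrm{Sp}_6$ by the exceptional theta lift of [GRS2]. A related transfer, to Shalika periods, appears in [GS]. On $\mathrm{Sp}_6\times\mathrm{Sp}_6$ we use an Ikeda type lift of $\tilde\pi$ to $\mathrm{Sp}_{12}$ as a kernel. Such kernels are due to Ikeda [Ik2]. Residual versions occur in [GSo], and Atobe [At2] related them to Fourier–Jacobi periods by seesaw identities. Our kernel turns the period into a Whittaker coefficient, and its adjoint turns the Whittaker coefficient into the period, with the factor $\frac12\mathcal L(\pi,\tau)$. Playing two such identities against each other is an idea of Waldspurger [Wa], also used in [GS].

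## 2. The groups $G_2$ and $\mathrm{Sp}_6$

Representations are spaces of smooth vectors, and linear maps are continuous at the archimedean places. We write $g\varphi$ for a right translate and $H_S=H(F_S)$. Adelic groups carry Tamagawa measures. The measure on $H_S$ is obtained by giving volume 1 to the integral points outside $S$, except that on $F_S^\times$ we use $d^\times a=da/|a|$.

### 2.1. Subgroups of $G_2$

Let $\mathbf x_\gamma(r)\in U_\gamma$ be the root elements. Put $\alpha'=2\alpha+\beta$, $\beta'=-(3\alpha+\beta)$, and
$$V_1=U_{3\alpha+\beta}U_{3\alpha+2\beta},\qquad Z=U_{\alpha'}V_1,\qquad V'=U_\beta U_{\alpha+\beta}Z .$$
Then $J/V_1$ is the Jacobi group, and its center $U_{\alpha'}$ acts on $\rho$ by $\psi^{-1}$. We view $\psi$ as a character of $V'$ through the coordinate of $\alpha'$. Let $T=\{t(a)\}$ be the diagonal torus of $\mathrm{SL}_2\subset J$.

For a character $\chi$ of $F_v^\times$, let $\rho(\chi)$ be the space of Schwartz sections on $J(F_v)$ satisfying
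$$\xi(v'\,t(a)j)=\psi^{-1}(v')\chi(a)|a|^{3/2}\xi(j),\qquad v'\in V'.$$
If $\tilde\pi_v$ is a principal series and $\tau_v=\chi_v\times\chi_v^{-1}$, then evaluation at $0$ in the Schrödinger model identifies $\rho_v$ with $\rho(\chi_v)$. For unitary $\chi_v$ the inner product is the integral over $TV'\backslash J$. We fix an equivariant isometry $\xi\mapsto\xi_S$ from the vectors of $\rho$ spherical outside $S$ onto $\rho_S=\otimes_{v\in S}\rho_v$.

The roots $\alpha',\beta'$ form a simple system. Let $U'$ be the corresponding maximal unipotent subgroup. Let $W_\varphi$ be the Whittaker function of $\varphi$ for the character $\psi(u_{\alpha'}+u_{\beta'})$ of $U'$. Ginzburg's integral is
$$Z_S(\varphi,\xi)=\int_{V'_S\backslash J_S}\Lambda_\varphi(j)\xi_S(j)\,dj,\qquad \Lambda_\varphi(g)=\int_{\mathbb A}W_\varphi(\mathbf x_{3\alpha+\beta}(r)g)\,dr.\tag{2.1}$$
Its convergence will follow from Lemma 2.1 and Proposition 7.2.

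### 2.2. Subgroups of $\mathrm{Sp}_6$

Let $e$ be a nonzero vector in a symplectic space. For $x\in e^\perp$ put
$$u_e(x)y=y+\langle y,e\rangle x+\langle y,x\rangle e,\qquad z_e(t)y=y+t\langle e,y\rangle e .$$
The $u_e(x)$ form a Heisenberg group $\mathscr H(e)$ with center $\{z_e(t)\}$. For $v\in e^\perp$ and an automorphic function $f$, let $f_{e,v}$ be the Fourier coefficient of $f$ for the character $u_e(x)\mapsto\psi(\langle v,x\rangle)$.

Let $G=\mathrm{Sp}(W)$, where $W$ has symplectic basis $e_1,e_2,e_3,f_3,f_2,f_1$. Let $\mathrm{GL}_3\ltimes N_E$ be the stabilizer of $E=\mathrm{span}(e_1,e_2,e_3)$, and let $n_{ij}(r)\in\mathrm{GL}_3$ be the elementary matrices. Let $N$ be the upper unitriangular subgroup of $G$, with $\psi_N(n)=\psi(n_{12}+n_{23}+n_{34})$. Let $w\in\mathrm{GL}_3$ be the permutation $e_1\mapsto e_2\mapsto e_3\mapsto e_1$.

Let $\mathcal J$ be the stabilizer of $e_2$ in $\mathrm{Sp}_4=\mathrm{Sp}(\mathrm{span}(e_2,e_3,f_3,f_2))$, and put
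$$J'=\mathcal J\ltimes\mathscr H(e_1),\qquad \mathcal N=\mathcal J\cap N_E,\qquad R'=\mathcal N\mathscr H(e_1),\qquad t(a)=\mathrm{diag}(1,1,a).$$
We again write $T=\{t(a)\}$. Lemma 7.1 fixes an $F$-isomorphism $\iota:\mathcal J\to J/V_1$ with $\iota(z_{e_2}(r))=\mathbf x_{\alpha'}(r)$ and $\iota(\mathcal N)=V'/V_1$. We transport $\rho$ and $\rho(\chi)$ to $\mathcal J$ by $\iota$, and extend them to $J'$ by the character $\psi^{-1}(u_{12})$ of $\mathscr H(e_1)$. Thus $\rho(\chi)$ is induced from $TR'$.

For a cusp form $\varphi$ on $G$ with $\psi_N$-Whittaker function $W_\varphi$, define
$$\mathcal P(\varphi,\xi)=\int_{[J']}\varphi\,\xi,\qquad \Lambda_\varphi(g)=\int_{\mathbb A}W_\varphi(wn_{13}(r)g)\,dr,\qquad Z_S(\varphi,\xi)=\int_{R'_S\backslash J'_S}\Lambda_\varphi\,\xi_S .$$

We will often use the usual *support argument*. Suppose that right translation by a unipotent one-parameter subgroup multiplies the value of a Fourier coefficient at $g$ by $\psi(c(g)r)$. Then that value vanishes unless $c(g)$ is integral outside $S$. At the places in $S$ it decreases rapidly in $c(g)$, by smoothness and integration by parts. For example, for $g\in G_S$ the integral $\Lambda_\varphi(g)$ reduces to a rapidly convergent integral over $F_S$.

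### 2.3. The near equivalence class of $\Pi$

Let $\mathcal A_\Pi$ be the space of functions of uniform moderate growth on $[G]$ which are spherical outside $S$ and have the Hecke eigenvalues of $\Pi$.

**Lemma 2.1.**

1. *$\mathcal A_\Pi$ consists of cusp forms. It is a finite sum of pairwise non-isomorphic irreducible $G_S$-modules, and $\dim\mathrm{Hom}_{J'_S}(\mathcal A_\Pi\otimes\rho_S,\mathbb C)\le1$.*
2. *There is exactly one summand $\Sigma$ on which $W_\varphi$ is not identically zero. If $\rho_S$ is a principal series, then $Z_S$ converges absolutely and is nonzero on $\Sigma\otimes\rho_S$.*

*Proof.* A nonzero constant term would force $\Pi$ to contain $\varrho\boxplus\varrho^\vee$ for some cuspidal $\varrho$. This contradicts the Jacquet–Shalika classification. By [Ar], the summands occur with multiplicity one, and their local components lie in the generic $L$-packets attached to the $\Pi_v$. By the local Gan–Gross–Prasad theorem [GGP, At1, Ch, CCZ], the Fourier–Jacobi multiplicities in such a packet add up to at most one. This proves (1).

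A $\psi_N$-generic summand exists by descent [GRS4], since $S$ is large. The exponents of the generic unitary representations $\Pi_v$ are less than $1/2$. By [LM] and [Wl, §15.2] there is therefore $\theta<1/2$ such that, for $k$ in the maximal compact subgroup of $G_S$,
$$|W_\varphi(\mathrm{diag}(a_1,a_2,a_3)k)|\ll|a_1|^{3-\theta}|a_2|^{2-\theta}|a_3|^{1-\theta},\tag{2.2}$$
with rapid decrease in $a_1/a_2$, $a_2/a_3$ and $a_3$. In $Z_S$ the integral over $T_S$ is then dominated by that of $|a|^{1/2-\theta}$ times a rapidly decreasing function. So $Z_S$ converges.

If $Z_S$ vanished on a generic summand, then
$$\iint W_\varphi(n_{21}(r)\,\mathrm{diag}(a,1,1))\chi(a)|a|^{-3/2}\,dr\,d^\times a=0$$
for all $\varphi$ in it. Translating $\varphi$ by $n_{13}(y)$ multiplies the integrand by $\psi(ary)$, which isolates $r=0$. Translating by $n_{12}(b)$ then multiplies it by $\psi(ab)$, which isolates $a=1$. This gives $W_\varphi(1)=0$, a contradiction. The uniqueness of $\Sigma$ now follows from (1), applied to any unitary principal series. $\square$

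## 3. An Ikeda type representation

### 3.1. Construction

Let $\mathrm{Ind}_n(\chi)$ be the normalized degenerate principal series of $\mathrm{Sp}_{2n}(F_v)$ induced from $\chi\circ\det$. It consists of sections of a line bundle on the variety of Lagrangians.

We use the following facts on the Saito–Kurokawa lift of $\tilde\pi$ [PS]. Its Fourier–Jacobi module for $\psi^{-1}$ is $\rho$, both locally and globally. So its restriction to $\mathrm{Sp}_4$ has an irreducible constituent $I_2$ whose coefficients $\int_{F\backslash\mathbb A} f(z_{e_2}(t)j)\psi(t)\,dt$ give $\rho$, and $I_{2,v}$ depends only on $\tilde\pi_v$. The representation $I_2$ is either cuspidal or the residue at $s=1/2$ of the Siegel Eisenstein series of $\tau|\cdot|^s$. Each $I_{2,v}$ is tempered or the Langlands quotient attached to $\tau_v|\cdot|^{1/2}$. If $\rho_v=\rho(\chi_v)$, then $I_{2,v}=\mathrm{Ind}_2(\chi_v)$.

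**Lemma 3.1.** *There is an irreducible automorphic representation $I$ of $\mathrm{Sp}_{12}(\mathbb A)$ whose constant term along the parabolic with Levi $\mathrm{GL}_2\times\mathrm{GL}_2\times\mathrm{Sp}_4$ identifies it with the Langlands subrepresentation of*
$$\mathrm{Ind}\big(\tau|\cdot|^{-5/2}\otimes\tau|\cdot|^{-3/2}\otimes I_2\big).$$
*If $\rho_v=\rho(\chi_v)$, then $I_v\cong\mathrm{Ind}_6(\chi_v)$.*

*Proof.* Suppose that $I_2$ is cuspidal, and consider the Eisenstein series of $\tau|\cdot|^{s_1}\otimes\tau|\cdot|^{s_2}\otimes I_2$ near $(5/2,3/2)$. The exponents of $\tau_v$ are less than $1/2$. So the local induced representations at this point are quotients of standard modules, and the local intertwining integrals converge. We have
$$L^S(s,\tau\times I_2)=L^S(s,\tau)\,L^S(s+\tfrac12,\tau\times\tau)\,L^S(s-\tfrac12,\tau\times\tau).$$
Hence the rank one operators for the two simple relative roots have simple poles, along $s_1-s_2=1$ and $s_2=3/2$, and the others are holomorphic. Only the longest Weyl element survives in the constant term of the double residue. The residue is therefore the image of the long intertwining operator, as required. If $I_2$ is residual, argue in the same way with $\tau\otimes\tau\otimes\tau$ at $(5/2,3/2,1/2)$.

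Now let $\chi=\chi_v$, which is unitary or is unramified with exponent less than $1/2$. For even $n$, $\mathrm{Ind}_n(\chi)$ is irreducible and isomorphic to $\mathrm{Ind}_n(\chi^{-1})$ [KR1, KR2]. (Over $\mathbb C$, its unitary completion is already irreducible under the opposite Siegel parabolic.) Embed it in $\chi|\cdot|^{-(n-1)/2}\rtimes\mathrm{Ind}_{n-1}(\chi|\cdot|^{1/2})$, and apply a nonzero intertwining map to $\mathrm{Ind}_{n-1}(\chi^{-1}|\cdot|^{-1/2})$. Restriction of sections to $\mathrm{Sp}_{2n-2}$ is surjective, so we obtain a nonzero map
$$\mathrm{Ind}_n(\chi)\longrightarrow\tau_v|\cdot|^{-(n-1)/2}\rtimes\mathrm{Ind}_{n-2}(\chi).$$
Taking $n=6$ and $n=4$ proves the last assertion. $\square$

### 3.2. Fourier coefficients

For a Lagrangian $L$ and an isotropic subspace $X$, put $L^X=(L\cap X^\perp+X)/X$. If $e,v$ span an isotropic plane $Y$, let $U(e,v)$ be the unipotent radical of the stabilizer of $Y$.

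**Lemma 3.2.** *Consider a linear map on $\mathrm{Ind}_n(\chi)$ which transforms under $u_e(x)$ by $\psi(\langle v,x\rangle)$. It is determined by its restriction to sections with compact support in $\{L:e\notin L\}$. On these it factors through integration along the $\mathscr H(e)$-orbits in $\{L:e\notin L,\ L\cap Y\neq0\}$. This integration is a surjection onto the representation $\mathrm{Ind}_{n-2}(\chi)$ of $\mathrm{Sp}(Y^\perp/Y)$. In particular the map is invariant under $U(e,v)$.*

*Proof.* The group $\mathscr H(e)$ fixes every $L$ containing $e$ and acts unipotently on the jets there. So no equivariant distribution is supported on these $L$.

On the complement, the orbits are the fibers of $L\mapsto L^{\mathrm{span}(e)}$, and the stabilizer of $L$ is $u_e(L\cap e^\perp)$. The character is trivial on the stabilizer exactly when $L\cap Y\neq0$. The equations $\langle v,x\rangle=0$, for $x\in L\cap e^\perp$, cut out this locus transversally. Hence no normal derivatives occur.

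The remaining orbits are indexed by $L^Y$. Integration along them lowers the exponent $(n+1)/2$ of the line bundle by 1. Finally, $U(e,v)$ preserves each of these orbits together with its equivariant measure. $\square$

Apply this at one place outside $S$ and use strong approximation. For $\Phi\in I$ we get:
$$\Phi_{e,v}\ \text{is left invariant under}\ U(e,v)(\mathbb A).\tag{3.1}$$
Thus $\Phi_{e,v}$ defines an automorphic function on $\mathrm{Sp}(Y^\perp/Y)$, and that function satisfies (3.1) too.

Realize $\mathrm{Sp}_{12}$ on $W\oplus W^-$, where $W^-$ has the opposite form. Write $x=(x,0)$ and $\bar x=(0,x)$. Put
$$y_1=e_1,\quad y_2=e_2+\bar e_1,\quad y_3=-\bar e_1,\quad y_4=e_3+\bar e_2,\qquad X=\mathrm{span}(y_1,\dots,y_4),$$
$$\Phi^{(1)}=(\Phi_{y_1,y_2})_{y_3,y_4},\qquad \Phi^{(2)}=(\Phi_{y_3,y_4})_{y_1,y_2}.$$
By (3.1), each $\Phi^{(i)}$ is a constant term as in Lemma 3.1, followed by the Whittaker coefficients on both factors $\mathrm{GL}_2$. The group $1\times\mathcal J$ fixes $X$ pointwise. It acts in the standard way on $X^\perp/X$, which has basis $\bar e_2,\bar e_3,\bar f_3,\bar f_2+f_3$. So we obtain maps $\ell_i:I\to\rho$ by
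$$\ell_i(\Phi)(j)=\int_{F\backslash\mathbb A}\Phi^{(i)}(1,z_{e_2}(t)j)\psi(t)\,dt.$$
Put $\ell=\ell_1$. Since $e_2\equiv-\bar e_1$ modulo $y_2$ and $e_3\equiv-\bar e_2$ modulo $y_4$, we have
$$\ell((n,j)\Phi)=\psi_N(n)\rho(j)\ell(\Phi),\qquad n\in N(\mathbb A),\ j\in J'(\mathbb A).\tag{3.2}$$

**Lemma 3.3.** *On vectors spherical outside $S$, $\ell$ is a nonzero map $I_S\to\rho_S$. Up to a scalar it depends only on $\tilde\pi_S$.*

*Proof.* Locally, $\ell$ is composed of the Langlands embedding, two Whittaker functionals of $\tau_v$, and the map $I_{2,v}\to\rho_v$. Each is unique up to a scalar. For $v\notin S$, each is nonzero on the spherical vector. For the last map this is the $\mathrm{SL}_2$ Jacquet integral $1-\chi_v(\varpi_v)q_v^{-3/2}\ne0$. $\square$

**Lemma 3.4.** *We have $\ell(\Phi)=\int_{\mathbb A^2}\ell_2\big((n_{13}(r)n_{23}(s),1)\Phi\big)\psi(-s)\,dr\,ds$.*

*Proof.* Take the constant term along the stabilizer of $X$, and view it as a function on $\mathrm{GL}(X)$. Let $u_{ij}$ be the root subgroups for the basis $y_i$. All coefficients below are taken for the character $\psi(u_{12}+u_{34})$.

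At a place outside $S$, the geometric lemma shows that the Jacquet module of $\mathrm{Ind}_6(\chi_v)$ is filtered, under $\mathrm{GL}(X)$, by representations induced from characters of $\mathrm{GL}_i\times\mathrm{GL}_{4-i}$. These have no third or fourth Bernstein–Zelevinsky derivative. Hence the coefficient along $\{14,24,34\}$ is invariant under $u_{13},u_{23}$. Likewise the coefficient along $\{31,32,34\}$ is invariant under $u_{41},u_{42}$. So $\Phi^{(1)}$ is the coefficient along $\{12,34,14,24\}$, and $\Phi^{(2)}$ is the one along $\{12,34,31,32\}$.

Exchange the root $31$ for $14$, and then $32$ for $24$ [GRS4, Lemma 7.1]. In both cases the commutator is $34$. This gives
$$\Phi^{(1)}(g)=\int_{\mathbb A^2}\Phi^{(2)}(u_{14}(r)u_{24}(s)g)\,dr\,ds .$$
Finally, $n_{13}(r)n_{23}(s)$ acts trivially on $X^\perp/X$, and it acts on $X$ as $u_{34}(s)u_{14}(r)u_{24}(s)$. $\square$

## 4. Two global integrals

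For $\Phi\in I$ and $\varphi\in\mathcal A_\Pi$, put
$$K_\Phi\varphi(g')=\int_{[G]}\Phi(g',g)\varphi(g)\,dg,\qquad K_\Phi^*\varphi(g)=\int_{[G]}\overline{\Phi(g',g)}\varphi(g')\,dg' .$$
The graphs $\Gamma_g=\{gx+\bar x:x\in W\}$ form a dense open $G\times G$-orbit of Lagrangians. So $\mathrm{Ind}_6(\chi_v)$ embeds in $C^\infty(G(F_v))$, on which $(g',g'')$ acts by $\Psi\mapsto\Psi(g'^{-1}\cdot g'')$. For $v\notin S$ the spherical vector becomes a bi-invariant function, which commutes with the spherical Hecke algebra. Therefore $K_\Phi$ and its adjoint $K_\Phi^*$ preserve $\mathcal A_\Pi$.

### 4.1. The Whittaker coefficient of $K_\Phi\varphi$

**Proposition 4.1.** *We have $W_{K_\Phi\varphi}(1)=\int_{J'(\mathbb A)\backslash G(\mathbb A)}\mathcal P\big(g\varphi,\ell((1,g)\Phi)\big)\,dg$.*

*Proof.* We compute the $(N,\psi_N)$-coefficient of $\Phi$ in the first variable. Integrate over $\mathscr H(e_1)\subset G$, and expand along the Heisenberg group of $e_1$ in $\mathrm{Sp}_{12}$. The result is $\sum_{x\in W(F)}\Phi_{e_1,e_2+\bar x}$. By (3.1), the term $x=0$ is invariant under $n_{23}(\mathbb A)$, so it contributes nothing. The other terms are the translates of $\Phi_{y_1,y_2}$ by $1\times G(F)$, taken modulo the stabilizer of $e_1$.

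Repeat this for the function $\Phi_{y_1,y_2}$ on $\mathrm{Sp}_8$ and the vector $e_2\equiv y_3$. We get the sum of $(\Phi_{y_1,y_2})_{y_3,e_3+\bar x}$ over $x\in e_1^\perp/Fe_1$. The term $x=0$ is invariant under $z_{e_3}(\mathbb A)$ and contributes nothing. The other terms form one orbit, represented by $x=e_2$, with stabilizer $J'$.

Only the integral over $z_{e_3}$ remains, and $(z_{e_3}(t),z_{e_2}(t))$ acts trivially on $X^\perp/X$. So the coefficient equals
$$\sum_{\gamma\in J'(F)\backslash G(F)}\ell((1,\gamma g)\Phi)(1).$$
These Fourier expansions converge absolutely, with moderate growth in $g$. We may therefore integrate against $\varphi$ and unfold. $\square$

### 4.2. The period of $K_\Phi^*\varphi$

Let $Q\cong\mathrm{Sp}_4\ltimes\mathscr H(e_3)$ be the stabilizer of $e_3$ in $G$. Put $R=N\cap Q$ and $\mathrm{GL}_2=\mathrm{GL}(\mathrm{span}(e_1,e_2))$. Let $\|q\|$ be the extension of $|\det|$ from $\mathrm{GL}_2(\mathbb A)$ to $Q(\mathbb A)$ given by the Iwasawa decomposition of $\mathrm{Sp}_4$. Define
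$$m(g)=\int_{[\mathcal J]}\Phi_{y_3,y_4}(g,j)\overline{\xi(j)}\,dj,\qquad h(g)=\big\langle\ell_2((g,1)\Phi),\xi\big\rangle .$$
The function $q\mapsto m(qg)$ is automorphic on $Q$ and has central character $\psi$. Let $m_0$ be the $(N_E,\psi_N)$-coefficient of $m$. By Lemma 3.1,
$$\text{the function } a\mapsto h(ag)\text{ on }\mathrm{GL}_2(\mathbb A)\text{ lies in the Whittaker model of }\tau|\det|^2 .\tag{4.1}$$
The exponent is $7/2-3/2$, where $7/2$ comes from the modulus character.

**Lemma 4.2.** *The $(R,\psi_N)$-coefficient of $m$ is $h$.*

*Proof.* Put $f=\Phi_{y_3,y_4}$, a function on $\mathrm{Sp}_8$. We have $R=(\mathscr H(e_1)\cap Q)\mathcal N$. Integration over the first factor gives $\sum f_{e_1,v}$, summed over $v=e_2+ce_3+\bar x$ with $c\in F$ and $x\in\mathrm{span}(e_3,f_3)$.

Suppose that $x=0$ and $c\ne0$. Then $z_v(t)\in\mathcal N$ fixes $f_{e_1,v}$ by (3.1), while $\psi_N(z_v(t))=\psi(c^2t)$. So these terms contribute nothing.

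Since $e_3\equiv-\bar e_2$, the terms with $x\neq0$ form one orbit under $1\times\mathcal J(F)$. It is represented by $v=e_2+\bar e_3$, with stabilizer $1\times\mathcal N$. Modulo $v$ we also have $e_2\equiv-\bar e_3$. So by (3.1), the group $1\times\mathcal N$ acts on $f_{e_1,v}$ through $\mathcal N\times1$. After integration over $\mathcal N\times 1$ against $\psi_N^{-1}$, it acts by the $T$-invariant character which is $\psi^{-1}$ on the center of $\mathcal J$. Unfolding produces the coefficient of $\xi$ for this character. That coefficient vanishes, because $\tilde\pi$ is cuspidal.

Only $v=e_2\equiv y_2$ is left, and it gives $h$. $\square$

**Lemma 4.3.** *For $g\in G(\mathbb A)$, the function $q\mapsto m(qg)$ is one half of the value at $s=0$ of the Eisenstein series*
$$\sum_{\gamma\in(\mathrm{GL}_2N_E)(F)\backslash Q(F)}m_0(\gamma qg)\|\gamma q\|^s .$$

*Proof.* Pairing with theta series over $[\mathscr H(e_3)]$ turns $m(\cdot\,g)$ into genuine functions $m'$ of uniform moderate growth on $\widetilde{\mathrm{Sp}}_4$. These determine $m(\cdot\,g)$. It suffices to prove that $m'=\frac12E(f,0)$, where $f$ is the Siegel constant term of $m'$.

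We first find the Hecke eigenvalues of $m'$. At an unramified place, the Fourier–Jacobi module of $\mathrm{Ind}_4(\chi_v)$ is a degenerate principal series of $\widetilde{\mathrm{Sp}}_6$ [Ik1]. The function $m'$ arises by pairing it with $\tilde\pi_v$ over the second factor of $\widetilde{\mathrm{Sp}}_4\times\widetilde{\mathrm{SL}}_2$. Restriction to the dense orbit embeds this principal series in the representation of $\widetilde{\mathrm{Sp}}_4$ induced from a character of $\widetilde{\mathrm{GL}}_1$ and from $C^\infty(\widetilde{\mathrm{SL}}_2)$. So on the spherical vector, the Hecke algebra of $\widetilde{\mathrm{Sp}}_4$ acts through that of $\widetilde{\mathrm{SL}}_2$.

Consequently all the functions $m'$ share one system of eigenvalues. By Lemmas 3.3 and 3.4, $h\neq0$ for some data. Lemma 4.2 and (4.1) then show that the system is that of $\mathrm{Ind}(\tau)$, with parameter $\tau\boxplus\tau$.

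By the Jacquet–Shalika classification, the constant terms of $m'$ along the other proper parabolics vanish. So $f$ is cuspidal on $\mathrm{GL}_2$, and $f\in\mathrm{Ind}(\tau)$ by (4.1). The parameter $\tau\boxplus\tau$ is not elliptic, so no cusp form has these eigenvalues [GI, Theorem 1.1]. Hence $m'$ is determined by $f$. In particular it is an eigenfunction of the Casimir operator.

Let $M(s)$ be the intertwining operator [MW]. For $f'\in\mathrm{Ind}(\tau)$ and small imaginary $s\neq0$, the Maass–Selberg relation reads
$$\langle\wedge^{C}E(f',s),m'\rangle=\frac{e^{sC}\langle f',f\rangle-e^{-sC}\langle M(s)f',f\rangle}{s},$$
where $\wedge^C$ is truncation. The left side is holomorphic at $s=0$, and $M(0)$ is a unitary involution. Hence $M(0)f=f$. So $\frac12E(f,0)$ has constant term $f$, and it equals $m'$. $\square$

**Proposition 4.4.** *We have $\overline{\mathcal P(K_\Phi^*\varphi,\xi)}=\frac12\int_{Q(\mathbb A)\backslash G(\mathbb A)}\mathcal Z(0,g)\,dg$, where $\mathcal Z(s,g)$ is the meromorphic continuation of*
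$$\int_{R(\mathbb A)\backslash Q(\mathbb A)}\overline{W_\varphi(qg)}\,h(qg)\|q\|^s\,dq .$$

*Proof.* Integrating $\Phi$ over $1\times\mathscr H(e_1)$ against $\bar\xi$ gives $\sum_{x\in W(F)}\Phi_{y_3,x+\bar e_2}$. The term $x=0$ is invariant under the center of $\mathcal J$ and drops out. Thus
$$\int_{[J']}\Phi(g,j)\overline{\xi(j)}\,dj=\sum_{\gamma\in Q(F)\backslash G(F)}m(\gamma g).$$
Integrate against $\bar\varphi$, unfold, and insert Lemma 4.3 in the inner integral over $[Q]$. For $\mathrm{Re}(s)\gg0$, this inner integral unfolds as in [GRS3]. Indeed, by cuspidality the $(N_E,\psi_N)$-coefficient of $\varphi$ is the sum of $W_\varphi(\gamma\,\cdot)$ over $(N\cap\mathrm{GL}_2)(F)\backslash\mathrm{GL}_2(F)$. Collapsing this sum and applying Lemma 4.2 gives $\mathcal Z(s,g)$. $\square$

## 5. Unramified calculation

**Lemma 5.1.** *The function $g\mapsto\ell((1,g)\Phi)$ is supported on $J'(F_v)G(\mathfrak o_v)$ at each $v\notin S$. It is rapidly decreasing on $J'_S\backslash G_S$.*

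*Proof.* By the Iwasawa decomposition, it suffices to consider $g=\mathrm{diag}(a_1,a_2,1)$. The map $\ell$ transforms by $\psi(\pm r)$ under three root elements: $(1,n_{12}(r))$, $(1,z_{e_2}(r))$ and $u_{e_1}(r\bar f_1)$. Conjugation by $(1,g)$ multiplies $r$ by $a_1/a_2$, $a_2^2$ and $a_1^{-1}$ respectively. The support argument gives both claims. $\square$

**Lemma 5.2.** *Write $g=\mathrm{diag}(a_1,a_2,a_3)n_{13}(r)n_{23}(r')k$. At $v\notin S$, $h(g)$ vanishes unless $a_3$ is a unit and $r,r'$ are integral. On $G_S$ we have $|h(g)|\ll|a_1a_2|^2|a_1/a_2|^{1/2-\epsilon}$, with rapid decrease in $a_1/a_2$, $a_3^{\pm1}$, $r$ and $r'$.*

*Proof.* The map $\ell_2$ transforms by $\psi(\pm t)$ under $(z_{e_3}(t),1)$ and $u_{\bar e_1}(tf_3)$. It is invariant under $u_{\bar e_1}(tf_1)$ and $u_{\bar e_1}(tf_2)$. Apply the support argument to these four subgroups. The quantities $c(g)$ are, up to sign, $a_3^2$, $a_3^{-1}$, $r/a_3$ and $r'/a_3$. The dependence on $a_1,a_2$ follows from (4.1), since $\tau_S$ is tempered. $\square$

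**Proposition 5.3.** *For $\Phi\in I$ and $\varphi\in\mathcal A_\Pi$ we have the absolutely convergent formulas*
$$W_{K_\Phi\varphi}(1)=\int_{J'_S\backslash G_S}\mathcal P\big(g\varphi,\ell((1,g)\Phi)\big)\,dg,\tag{5.1}$$
$$\mathcal P(K_\Phi^*\varphi,\xi)=\tfrac12\mathcal L(\pi,\tau)\int_{N_S\backslash G_S}W_\varphi(g)\big\langle\xi,\ell((g,1)\Phi)\big\rangle\,dg.\tag{5.2}$$

*Proof.* Formula (5.1) follows from Proposition 4.1 and Lemma 5.1.

By Lemma 5.2, the outer integral in Proposition 4.4 reduces to $Q_S\backslash G_S$. The factor of $\mathcal Z(s,g)$ at $v\notin S$ reduces to a sum over $\mathrm{diag}(\varpi^{\lambda_1},\varpi^{\lambda_2},1)$ with $\lambda_1\ge\lambda_2\ge0$. By the Casselman–Shalika formula and (4.1), the function $\overline{W_\varphi}$, the function $h$ and the measure contribute
$$q^{-3\lambda_1-2\lambda_2}\,\mathrm{ch}^{\mathrm{SO}_7}_{(\lambda_1,\lambda_2,0)}(\Pi_v),\qquad q^{-5\lambda_1/2-3\lambda_2/2}\,\mathrm{ch}^{\mathrm{GL}_2}_{\lambda}(\tau_v),\qquad q^{5\lambda_1+3\lambda_2}.$$
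Here $q=q_v$, and the characters are evaluated at the Satake parameters. The algebra $\mathrm{Sym}(\mathbb C^7\otimes\mathbb C^2)$ is the tensor product of its $\mathrm{SO}_7$-invariants $\mathrm{Sym}(\mathrm{Sym}^2\mathbb C^2)$ and its harmonic part. So the local factor is
$$\sum_\lambda\mathrm{ch}^{\mathrm{SO}_7}_{(\lambda_1,\lambda_2,0)}(\Pi_v)\,\mathrm{ch}^{\mathrm{GL}_2}_\lambda(\tau_v)\,q^{-(s+1/2)(\lambda_1+\lambda_2)}=\frac{L(s+\frac12,\Pi_v\times\tau_v)}{L(2s+1,\tau_v,\mathrm{Sym}^2)} .$$

By (2.2) and Lemma 5.2, $\int_{R_S\backslash G_S}|W_\varphi h|$ is dominated by the integral of $|a_1|^{1/2-\theta-\epsilon}|a_2|^{1/2-\theta+\epsilon}$ against a function rapidly decreasing in $a_1/a_2$ and $a_2$. This is finite, so we may set $s=0$ in the integral at $S$. We obtain
$$\overline{\mathcal P(K_\Phi^*\varphi,\xi)}=\tfrac12\mathcal L(\pi,\tau)\int_{R_S\backslash G_S}\overline{W_\varphi(g)}\,h(g)\,dg .$$
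Now integrate first over $R_S\backslash N_S$ and apply Lemma 3.4. The adelic integral there reduces to $F_S^2$ by Lemma 5.2. Since $\mathcal L(\pi,\tau)$ is real, conjugation gives (5.2). $\square$

## 6. Some local theory

### 6.1. The open orbit

In this subsection $\rho_S=\rho(\chi)$ for a unitary character $\chi$ of $F_S^\times$. Then $I_S=\mathrm{Ind}_6(\chi)$ contains $C_c^\infty(G_S)$, as the sections with compact support in the set of graphs. For $\Psi\in C_c^\infty(G_S)$ put
$$\Psi_N(g)=\int_{N_S}\Psi(ng)\psi_N(n)\,dn,\qquad B_\Psi(g)=\iint\Psi_N(wn_{13}(r)t(a)g)\chi^{-1}(a)|a|^{-3/2}\,dr\,d^\times a .$$

**Lemma 6.1.** *There is $\kappa\ne0$ such that $\ell(\Psi)_S=\kappa\,B_\Psi|_{J'_S}$ for all $\Psi\in C_c^\infty(G_S)$.*

*Proof.* Apply Lemma 3.2 to $(y_1,y_2)$ and then to $(y_3,y_4)$, one place at a time. This expresses $\ell$ through two integrations and a map $\mathrm{Ind}_2(\chi)\to\rho(\chi)$ on $X^\perp/X$. The last map is nonzero by Lemma 3.3.

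The center of $\mathcal J$ fixes the Lagrangians of $X^\perp/X$ that contain $e_3$. So, as in Lemma 3.2, the last map is determined on their complement. The complement is the $\mathcal J$-orbit of $L_0=\mathrm{span}(\bar e_3,\bar f_2+f_3)$. The stabilizer of $L_0$ and the center generate $T\mathcal N$. Hence the map is integration over the center, with values in $\rho(\chi)$, followed by an endomorphism of $\rho(\chi)$. By Schur's lemma that endomorphism is a nonzero scalar.

A graph $\Gamma_g$ meets $W$ trivially. So it does not contain $y_1$. If it satisfies the incidence conditions of Lemma 3.2, a dimension count shows that its first reduction does not contain $y_3$ and its second does not contain $e_3$. Thus all three integral formulas apply to $\Psi$. The incidence conditions say that
$$ge_1\in e_2+\mathrm{span}(e_1),\qquad ge_2\in e_3+\mathrm{span}(e_1,e_2).$$
They define the closed double coset $NwJ'$. Moreover $\Gamma_w^X=L_0$.

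It follows that $\ell(\Psi)_S(1)$ is the integral of $\Psi$ over $(NwTR')_S$ against a nowhere vanishing smooth density. By (3.2), this density has the same equivariance under $N\times TR'$ as the one defining $B_\Psi(1)$. So the two are proportional. $\square$

Write $\Psi\varphi=\int\Psi(g)\,g\varphi\,dg$ and $\Psi^*(g)=\overline{\Psi(g^{-1})}$.

**Lemma 6.2.** *For $\varphi\in\Sigma$,*
$$\int_{J'_S\backslash G_S}Z_S\big(g\varphi,B_\Psi(\cdot\,g)\big)\,dg=W_{\Psi\varphi}(1),\qquad \int_{N_S\backslash G_S}W_\varphi(g)\langle\xi_S,B_{(g,1)\Psi}\rangle\,dg=Z_S(\Psi^*\varphi,\xi).$$

*Proof.* The first integral converges absolutely by Lemmas 2.1, 5.1 and 6.1. Combining the integrations, it equals
$$\int_{N_S\backslash G_S}W_\varphi(g)\iint B_\Psi(w^{-1}n_{13}(y)n_{12}(b)g)\psi(b)\,dy\,db\,dg .$$
We have $wn_{13}(r)t(a)w^{-1}=n_{21}(r)\,\mathrm{diag}(a,1,1)$. Moving $n_{13}(y)$ to the left produces $\psi(-ary)$, so Fourier inversion in $y$ sets $r=0$. Moving $n_{12}(b)$ to the left then produces $\psi(-ab)$, so inversion in $b$ sets $a=1$. The inner integral is therefore $\Psi_N(g)$, which proves the first formula.

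For the second, absorb the integral over $a$ into the one over $J'_S$. This gives
$$\langle\xi_S,B_{(g,1)\Psi}\rangle=\int_{R'_S\backslash J'_S}\xi_S(j)\iint\overline{\Psi(g^{-1}nwn_{13}(r)j)}\,\psi_N^{-1}(n)\,dn\,dr\,dj .$$
Now combine the integrals over $n$ and $g$, and use $\int_{G_S}W_\varphi(g)\overline{\Psi(g^{-1}x)}\,dg=W_{\Psi^*\varphi}(x)$. $\square$

### 6.2. Periods on $\mathrm{Sp}_6$

**Proposition 6.3.** *Theorems 1.1 and 1.3 hold with $\varphi\in\mathcal A_\Pi$ in place of $\varphi\in\pi$.*

*Proof.* Suppose first that $\rho_S=\rho(\chi)$. By Lemma 2.1, $\mathcal P=cZ_S$ on $\mathcal A_\Pi$ for a constant $c$. Equivariant maps from $C_c^\infty(G_S)$ to operators between two irreducible representations correspond to intertwining operators. Since $\mathcal A_\Pi$ is multiplicity free, there is a scalar $\lambda$ such that
$$K_\Psi\varphi=\lambda\,\Psi\varphi,\qquad K^*_\Psi\varphi=\bar\lambda\,\Psi^*\varphi\qquad(\varphi\in\Sigma).$$
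By Lemmas 6.1 and 6.2, formulas (5.1) and (5.2) become
$$\lambda=c\kappa,\qquad \bar\lambda c=\tfrac12\mathcal L(\pi,\tau)\,\bar\kappa .$$
Since $\kappa\neq0$, we get $|c|^2=\frac12\mathcal L(\pi,\tau)$.

Now let $\tilde\pi_1,\tilde\pi_2$ be as in Theorem 1.3. By Lemma 3.3, we can identify both Ikeda type representations with $I_S$ so that the two maps $\ell$ agree. There is nothing to prove if both periods vanish, so suppose that the first does not. By Lemma 2.1 there are a single summand $\Sigma^\natural$ of $\mathcal A_\Pi$ and an invariant form $p$ on $\Sigma^\natural\otimes\rho_S$ such that the periods are $c_1p$ and $c_2p$, with $c_1\neq0$.

Let $T_{i,\Phi}:\Sigma^\natural\to\Sigma$ be the component of the kernel operator attached to $\tilde\pi_i$. By (5.1),
$$W_{T_{i,\Phi}\varphi}(1)=c_iA(\Phi,\varphi),\qquad A(\Phi,\varphi)=\int_{J'_S\backslash G_S}p\big(g\varphi,\ell((1,g)\Phi)\big)\,dg .$$

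We claim that $A\ne0$. Translating $\Phi$ by $u_{e_1}(\bar x)$ multiplies the integrand by $\psi(-\langle g^{-1}e_1,x\rangle)$. So if $A=0$, the inner integral over $\{g:ge_1=e_1\}$ vanishes for all $\Phi$. On that set, translation by $u_{e_2}(\bar x)$ with $x\in e_1^\perp$ multiplies the integrand by $\psi(-\langle g^{-1}e_2,x\rangle)$. Hence $p(\varphi,\ell(\Phi))=0$ for all $\varphi$ and $\Phi$. This contradicts Lemma 3.3 and proves the claim.

Thus $T_1\ne0$. Since a vector of $\Sigma$ is determined by its Whittaker function, $T_2=(c_2/c_1)T_1$. By (5.2), for $\varphi\in\Sigma$,
$$c_i\,p(T_{i,\Phi}^*\varphi,\xi)=\tfrac12\mathcal L(\pi,\tau_i)\,A'(\Phi,\varphi,\xi),$$
where $A'$ does not depend on $i$. For $i=1$ the left side is not identically zero, because $\Sigma^\natural$ is irreducible. So $\mathcal L(\pi,\tau_1)\neq0$. Comparing the two equations gives $|c_2/c_1|^2=\mathcal L(\pi,\tau_2)/\mathcal L(\pi,\tau_1)$. $\square$

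## 7. Periods on $G_2$

### 7.1. The theta kernel

Let $\mathbb O$ be the split octonions, with norm $\mathrm N$, and let $\mathbb O_0$ be the trace zero part. Let $\Theta$ run over the automorphic minimal representation of split $E_7$, restricted to the dual pair $G_2\times G$. We use the following facts [GRS1, GRS2, KS].

The group $N_E$ lies in the 27-dimensional abelian unipotent radical of $E_7$. The characters of this radical are indexed by Hermitian $3\times3$ matrices $Y$ over $\mathbb O$, and restriction to $N_E$ replaces $Y$ by its real part. Only matrices of rank at most one occur in $\Theta$. The coefficient of such a $Y\ne0$ is invariant under the adelic points of any unipotent subgroup of $G_2\times\mathrm{GL}_3$ that fixes $Y$.

The rank one matrices with $Y_{22}=1$ are given by
$$Y_{12}=p,\quad Y_{23}=x,\quad Y_{13}=px,\quad Y_{11}=\mathrm N(p),\quad Y_{33}=\mathrm N(x),\qquad p,x\in\mathbb O .$$
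The $\psi$-coefficient of $\Theta$ along $z_{e_2}$ is a theta series for the Weil representation of $\mathbb O\otimes\mathrm{span}(e_1,e_3,f_3,f_1)$. It is attached to a Schwartz function $\phi_\Theta$ on $\mathbb O(\mathbb A)^2$, and $\phi_\Theta(p,x)$ is the coefficient of the matrix above.

The nonzero null vectors of $\mathbb O_0$ form one $G_2(F)$-orbit. A vector $p_0$ of weight $\alpha'$ has stabilizer $J$. The quadratic space $D=p_0^\perp/Fp_0$, with $p_0^\perp$ taken in $\mathbb O$, has weights $\pm\alpha,\pm(\alpha+\beta),0,0$. The group $V_1$ acts trivially on it.

Let $A\subset D$ be the span of the weights $\alpha$ and $\alpha+\beta$. Let $A^+$ be the sum of $A$ and an isotropic line of weight $0$. It is a $J$-stable maximal isotropic subspace. The map $x\mapsto p_0x$ and the derivative of $\mathbf x_{\alpha'}$ both span the line $\wedge^2A\subset\mathfrak{so}(D)$. So we can scale $p_0$, and then a vector $x_0$ of weight $-\alpha$, to get
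$$\mathbf x_{\alpha'}(s)x=x+sp_0x\quad(x\in D),\qquad \mathbf x_{\beta'}(s)p_0=p_0-sx_0.\tag{7.1}$$

**Lemma 7.1.** *There are an isomorphism $\iota$ as in §2.2 and a functional $\varepsilon$ on the minimal representation with the following properties. The functions $f_\Theta(g)=\varepsilon(g\Theta)$ on $G_2(\mathbb A)$ transform on the left under $Z(\mathbb A)$ by $\psi^{-1}$. They satisfy $f_{j\Theta}(g)=f_\Theta(\iota(j)^{-1}g)$ for $j\in\mathcal J(\mathbb A)$. Moreover,*
$$\int_{[\mathscr H(e_1)]}\int_{F\backslash\mathbb A}\Theta(g,uz_{e_2}(t))\psi(-u_{12}-t)\,dt\,du=\sum_{\gamma\in Z(F)\backslash G_2(F)}f_\Theta(\gamma g),\tag{7.2}$$
$$\int_{Z(\mathbb A)\backslash V'(\mathbb A)}f_\Theta(v')\psi(v')\,dv'=\int_{\mathbb A^2}\phi_\Theta(p_0,x_0+sp_0x_0+tp_0)\psi(-s)\,ds\,dt.\tag{7.3}$$

*Proof.* In (7.2), integrate first over $z_{e_2}$ and over the stabilizer of $e_2$ in $\mathscr H(e_1)$. This imposes $\mathrm N(p)=\mathrm{tr}(p)=\mathrm{tr}(px)=0$ and averages over $x\mapsto x+tp$. The remaining element $n_{12}(s)$ acts by $x\mapsto x+spx$. It fixes the terms with $p=0$, so these drop out. The other terms give
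$$\sum_{\gamma\in J(F)\backslash G_2(F)}\ \sum_{x\in D(F)}\phi^\flat_{\gamma g\Theta}(x),\qquad \phi^\flat(x)=\int_{\mathbb A}\phi(p_0,x+tp_0)\,dt .$$
The inner sum is a theta series for $D\otimes\mathrm{span}(e_3,f_3)$. By (7.1), its $\psi$-coefficient along $n_{12}$ is its $\psi^{-1}$-coefficient along $U_{\alpha'}$.

Take the partial Fourier transform along $A^+$. This gives the model on pairs $(x,x')\in(D/A^+)^2$. The group $\mathrm{SL}_2\subset\mathcal J$ acts linearly on the pair. The Heisenberg group of $\mathcal J$ translates $x$ and $x'$ by multiples of $1\in D$. The group $J$ acts through $D/A^+$. In each case the action also multiplies by $\psi$ of a polynomial over $F$.

The element $\mathbf x_{\alpha'}(s)$ multiplies by $\psi(s\,d(x,x'))$, where $d$ is a nonzero alternating form on the plane $D/A^\perp$. So the coefficient is the sum over the rational points of $\mathcal Y=\{d=-1\}$. Both $J/Z$ and the quotient of $\mathcal J$ by its center act simply transitively on $\mathcal Y$.

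Choose the base point $(x_0,x_0')\in\mathcal Y(F)$ with $x_0'$ of weight $-\alpha-\beta$, and let $\varepsilon$ be evaluation there. This gives (7.2). The stabilizer of the base point in $\mathcal J\times J/V_1$ acts on $\varepsilon$ by $\psi\circ\nu$, where $\nu$ is an $F$-homomorphism to $\mathbb G_a$ with $\nu(z_{e_2}(t),\mathbf x_{\alpha'}(s))=t-s$. The kernel of $\nu$ is the graph of an isomorphism $\iota$, and $\varepsilon$ is invariant under this graph.

The orbits of the base point under $\mathcal N$ and under $V'$ both equal $\{x_0\}\times(x_0'+\mathrm{span}(x_0,1))$. Hence $\iota(\mathcal N)=V'/V_1$. The left side of (7.3) is then an integral over $\mathcal N$ modulo the center. It undoes two of the three Fourier transforms, and restricts $x\in x_0+A^+$ to $\mathrm N(x)=\mathrm{tr}(x)=0$. This is the line $x_0+\mathrm{span}(p_0x_0)$, on which the remaining character is $\psi(-s)$. This proves (7.3). $\square$

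### 7.2. Transfer of the period

**Proposition 7.2.** *For each $\varphi\in\pi$ there is $\varphi'\in\mathcal A_\Pi$, independent of $\tilde\pi$, such that $\mathcal P(\varphi',\xi)=\mathcal P(\varphi,\xi)$ for all $\xi$, and $\Lambda_{\varphi'}(j)=\Lambda_\varphi(\iota(j))$ for all $j\in\mathcal J(\mathbb A)$.*

*Proof.* Consider first a theta lift $\eta(g')=\int_{[G_2]}\Theta(g,g')\varphi(g)\,dg$. It lies in $\mathcal A_\Pi$ by the matching of Hecke operators [SW]. Unfolding (7.2) gives
$$\mathcal P(\eta,\xi)=\int_{Z(\mathbb A)\backslash G_2(\mathbb A)}\mathcal P(g\varphi,\xi)f_\Theta(g)\,dg.\tag{7.4}$$

We next compute $W_\eta(w\,\cdot)$, which is a coefficient along $w^{-1}Nw$. Integration over $N_E$ leaves the pairs $(p,x)$ of orthogonal null vectors in $\mathbb O_0$. The pairs with $px=0$ are fixed by $n_{12}(s)$ and drop out. The others form the orbit of $(p_0,x_0)$, whose stabilizer is $U^0=U_\beta U_{\alpha+\beta}U_{3\alpha+2\beta}$.

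On this pair, $n_{12}(s)$ and $n_{31}(s)$ act as $\mathbf x_{\alpha'}(s)$ and $\mathbf x_{\beta'}(s)$, by (7.1). Up to rational rescaling, $n_{32}$ and $n_{13}$ act as $\mathbf x_{-\alpha}$ and $\mathbf x_{3\alpha+\beta}$. Since $U'=U_{\beta'}U_{\alpha'}U_{-\alpha}U^0$, there is $c\in F^\times$ with
$$W_\eta(wn_{13}(r))=\int_{U^0(\mathbb A)\backslash G_2(\mathbb A)}W_\varphi(\mathbf x_{3\alpha+\beta}(cr)g)\,\phi_{g\Theta}(p_0,x_0)\,dg .$$

Integrate first over $U_{\alpha'}(\mathbb A)$. This is a Fourier transform of $\phi_\Theta$ along $px$, at a frequency inversely proportional to $px$. The resulting kernel therefore also decreases rapidly as $px\to0$, and we may integrate over $r$ under the integral sign. Since $V'=U^0U_{\alpha'}U_{3\alpha+\beta}$, formula (7.3) now gives the case $j=1$ of
$$\Lambda_\eta(j)=\int_{Z(\mathbb A)\backslash G_2(\mathbb A)}\Lambda_{g\varphi}(\iota(j))f_\Theta(g)\,dg.\tag{7.5}$$
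The general case follows on replacing $\Theta$ by $j\Theta$.

It remains to choose $\Theta$. For $v\notin S$, the local factor of $\phi_\Theta$ is the characteristic function of $\mathbb O(\mathfrak o_v)^2$. Consider a torus element that multiplies $p_0$ by $a$. The support of $\phi_\Theta$ forces $|a|\ge1$, and equivariance under $U_{\alpha'}$ forces $|a|\le1$. Also $J(\mathfrak o_v)$ is transitive on $\mathcal Y(\mathfrak o_v)$. So the local factor of $f_\Theta$ is supported on $Z(F_v)G_2(\mathfrak o_v)$, with value 1 at the identity.

At $S$, the functions $\phi_\Theta$ form a nonzero space stable under the Schwartz algebra of the Heisenberg group. So they exhaust the Schwartz space. Hence every smooth $(Z_S,\psi^{-1})$-equivariant function with compact support modulo $Z_S$ is the $S$-component of some $f_\Theta$.

By the Dixmier–Malliavin theorem, $\varphi=\sum_i\pi(f_i)\varphi_i$ with $f_i\in C_c^\infty(G_2(F_S))$. Choose $\Theta_i$ with $f_{\Theta_i}(g)=\int_{Z_S}f_i(zg)\psi(z)\,dz$ on $G_2(F_S)$. Let $\varphi'$ be the sum of the lifts of the $\varphi_i$ by the $\Theta_i$. Formulas (7.4) and (7.5) give the proposition. $\square$

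*Proof of Theorems 1.1 and 1.3.* Proposition 7.2 gives $\mathcal P(\varphi,\xi)=\mathcal P(\varphi',\xi)$, with one $\varphi'$ for all $\tilde\pi$. In the principal series case it also gives $Z_S(\varphi,\xi)=Z_S(\varphi',\xi)$. Both theorems now follow from Proposition 6.3. $\square$

### 7.3. Petersson normalization

Let $\pi$ be as in Corollary 1.2, and give $\pi_S$ the Petersson inner product. Let $W^0$ be a Whittaker functional on $\pi_S$ such that $|W^0(\varphi)|^2$ is the regularized integral
$$\int_{U'_S}\langle u\varphi,\varphi\rangle\,\psi^{-1}(u_{\alpha'}+u_{\beta'})\,du .$$
Define $\alpha_S(\varphi,\xi)$ to be $|Z_S(\varphi,\xi)|^2$, computed over $F_S$ with $W^0(g\varphi)$ in place of $W_\varphi(g)$.

*Proof of Corollary 1.2.* By [Ge, Theorem 1.4 and Corollary 1.5],
$$|W_\varphi(1)|^2=\frac{\zeta^S(2)\zeta^S(6)}{|\mathcal S_\pi|\,L^S(1,\pi,\mathrm{Ad})}\,|W^0(\varphi)|^2 .$$
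The two Whittaker functionals are proportional. Substituting in Theorem 1.1 gives the corollary. $\square$

The factor $\alpha_S$ is the Ichino–Ikeda local period in the Plancherel normalization of [SV]. To see this, take the parabolic subgroup containing $U'$ whose Levi contains $U_{\pm\beta'}$. Its quotient by $U^0$ is the mirabolic subgroup of $\mathrm{GL}_3$. There the map
$$W\longmapsto\iint W(\mathbf x_{3\alpha+\beta}(r)t(a)\,\cdot)\chi(a)|a|^{-3/2}\,dr\,d^\times a$$
is a composite of two partial Fourier transforms. One exchanges $U_{\beta'}$ for $T$, and the other exchanges $U_{-\alpha}$ for $U_{3\alpha+\beta}$. By induction in stages, the map extends to a unitary isomorphism from the Whittaker $L^2$-space onto $L^2(J_S\backslash G_2(F_S),\bar\rho_S)$. It carries the Plancherel density $|W^0|^2$ of the first space to $\alpha_S$.

**Remark 7.3.** Propositions 5.3 and 7.2 hold for all tempered $\tilde\pi_S$. The principal series hypothesis is needed only to compare the two local integrals in (5.1) and (5.2), and to identify the result on $G_2$. When some $\tilde\pi_v$ is square-integrable, we expect the formula of Corollary 1.2 to remain true with the Plancherel density as local factor, but we have not proved this. We have also not treated lifts from $\mathrm{PGL}_3$, whose theta lifts to $\mathrm{Sp}_6$ are not cuspidal, or representations with non-tempered Arthur parameter.
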